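\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\title[Regulators and finite quotients]
{Regulators and the finite quotients of hyperbolic manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57K32, 20E18; Secondary 19F27, 22E40}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Zhat}{\widehat{\mathbb Z}}
\newcommand{\G}{{\mathbf G}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ch}{\operatorname{ch}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
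\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\begin{abstract}
We show that the algebraic $K$-theory classes of the flat bundles on a
closed aspherical manifold of odd dimension are determined by the
finite quotients of its fundamental group, provided this group is good
in the sense of Serre. Applying the Borel regulator, we deduce that in
every dimension the closed hyperbolic manifolds with good fundamental
group are determined by these finite quotients up to finitely many
possibilities. In dimension three we recover the integral lift of the
Bloch invariant, hence the volume and the Chern-Simons invariant.
\end{abstract}

\maketitle

\section*{Introduction}

Let $M$ be a closed hyperbolic manifold of dimension $n\geq 3$ and
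$\Gamma$ its fundamental group. Mostow rigidity guarantees that every
metric invariant of $M$ is an invariant of $\Gamma$, and algebraic
$K$-theory makes this explicit for the most basic ones. When $n$ is
odd, a suitable linear representation of $\Gamma$ carries the
fundamental class to an element of $K_n(\Qbar)\otimes\Q$ whose
regulator is the volume, see Goncharov \cite{Gon} and Kuessner
\cite{Kue}. For $n=3$ this element is the \emph{Bloch invariant} of
Neumann and Yang \cite{NY}. Matthey, Pitsch and Scherer \cite{MPS}
lifted it to an integral class $\gamma(M)\in K_3(\C)$, which depends
on a Spin-structure.

All these constructions use a representation with infinite image. One
may ask how much of the geometry can be recovered from the
\emph{finite quotients} of $\Gamma$ alone, or equivalently \cite{DFPR}
from its profinite completion $\widehat\Gamma$. We refer to Reid
\cite{Reid} for a survey of this problem. In dimension three, Liu
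\cite{Liu1} proved that only finitely many hyperbolic manifolds of
finite volume share a given profinite completion, and he showed in
\cite{Liu2} that in the closed case they all have the same volume if a
conjecture on $p$-adic regulators holds. In even dimensions the volume
is proportional to the Euler characteristic. The latter can be read
from $\widehat\Gamma$ as soon as $\Gamma$ is \emph{good}, which means
that $\Gamma$ and $\widehat\Gamma$ have the same cohomology with finite
coefficients. In odd dimensions $n\geq5$ neither argument applies: the
Euler characteristic vanishes, and \cite{Liu1} relies on the Thurston
norm and on surface dynamics. We know of no earlier finiteness result
in these dimensions.

Our main result covers all dimensions.

\medskip

\noindent{\bf Theorem~A.}
{\it Let $M$ be a closed hyperbolic manifold of dimension $n\geq3$
with good fundamental group. Up to isometry, there are only finitely
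many closed hyperbolic manifolds whose fundamental group is good and
has the same finite quotients as $\pi_1(M)$.}

\medskip

The hypothesis is satisfied by the arithmetic manifolds of simplest
type, by the hybrids of Gromov and Piatetski-Shapiro, and by the
manifolds coming from reflection groups, see Example~\ref{ex good}. We
know of no closed hyperbolic manifold for which it fails.

Theorem~A comes from a statement in which hyperbolic geometry plays no
role. Let $M$ be a closed oriented manifold of odd dimension $n$, and
let $\G$ be a closed subgroup scheme of $GL_d$ over $\Z$. Every
representation $\rho:\pi_1(M)\to\G(\Qbar)$ has a class
$\beta([M],\rho)\in K_n(\Qbar)\otimes\Q$. We write $B_\G(M)$ for the
set of these classes.

\medskip

\noindent{\bf Theorem~B.}
{\it Let $M$ and $N$ be closed oriented aspherical manifolds of odd
dimension $n\geq3$ whose fundamental groups are good and have the same
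finite quotients. Then, possibly after reversing the orientation of
$M$, we have an equality of finite sets
\[
B_\G(M)=B_\G(N)
\]
for every $\G$. In particular the flat bundles of a given rank defined
over $\Qbar$ have the same Borel regulators on $M$ and on $N$.}

\medskip

In dimension three the holonomy representation is singled out by its
volume, and the result holds integrally.

\medskip

\noindent{\bf Theorem~C.}
{\it Let $M$ and $N$ be closed orientable hyperbolic $3$-manifolds
whose fundamental groups have the same finite quotients. For each
orientation and Spin-structure on $N$ there are an orientation and a
Spin-structure on $M$ such that
\[
\gamma(M)=\gamma(N)\quad\text{in } K_3(\C).
\]
With these orientations, $M$ and $N$ have the same Bloch invariant,
the same volume and the same Chern-Simons invariant.}

\medskip

Thus the conclusion of \cite{Liu2} on the volume holds without the
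conjecture. We recall an announcement by X.~Xu that lattices in
$PSL_2(\C)$ are determined among themselves by their profinite
completions. We have not consulted that work. It would imply
Theorem~C, for which we therefore claim only an independent proof. In
odd dimensions $n\geq5$ we fall short of the analogous statement: we
prove that the volume lies in a finite set determined by the finite
quotients, not that it is unique, see Remark~\ref{rem limit}.

The idea of moving representations across a profinite isomorphism is
central to the work of Bridson, McReynolds, Reid and Spitler
\cite{BMRS}, and the idea of comparing their regulators is due to Liu
\cite{Liu2}. He works at one prime $p$, where the $p$-adic regulator is
not known to be injective. We reduce instead modulo all primes and use
\'etale Chern classes, whose rational injectivity is a theorem. The use
of Chebotarev's theorem to detect $K$-theory classes by their
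reductions goes back at least to Banaszak, Gajda and Kraso\'n
\cite{BGK}, and appears for the Bloch group in the work of Calegari,
Garoufalidis and Zagier \cite{CGZ}. Two further points have to be dealt
with. The representation that corresponds to a given one may change
with the prime, and a profinite isomorphism respects fundamental
classes only up to an element of $\Zhat^\times$. We settle both by
treating all coefficient primes $\ell$ at the same time.

\medskip

The article is organized as follows. In Section~\ref{sec degree} we
recall good groups and define the degree of a profinite isomorphism.
Section~\ref{sec classes} describes the $K$-theory class of a
representation and its \'etale realizations. The main step is
Theorem~\ref{transport}, which is proved in Section~\ref{sec reduction}.
Theorems~A and~B are deduced in Section~\ref{sec general}, and
Theorem~C in Section~\ref{sec three}. Appendix~\ref{sec volume}
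contains the comparison of the Borel class with the volume form. All
manifolds are connected, and $\Qbar$ is a subfield of $\C$.

\section{Finite quotients and fundamental classes}
\label{sec degree}

In this short section we explain how a profinite isomorphism acts on
fundamental classes.

\subsection{Good groups}

\begin{definition}[{\cite[I.2.6]{Ser}}]
A group $\Gamma$ is \emph{good} if the restriction map
$H^j(\widehat\Gamma;A)\to H^j(\Gamma;A)$, from continuous cohomology to
ordinary cohomology, is an isomorphism for all $j$ and all finite
$\Gamma$-modules $A$.
\end{definition}

By Shapiro's lemma, a subgroup of finite index in a good group is good.

\begin{example}
\label{ex good}
Virtually compact special groups are good, see \cite{MZ}. This class
contains the fundamental groups of all closed hyperbolic $3$-manifolds
\cite{Agol}. It also contains those of closed arithmetic hyperbolic
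manifolds of simplest type and of the hybrids built from them
\cite{BHW}, and those of closed manifolds that cover a hyperbolic
reflection orbifold \cite{HW}.
\end{example}

\subsection{The degree of a profinite isomorphism}

For a finite group $Q$ and $n>0$ the group $H_n(Q;\Z)$ is finite, so it
is a $\Zhat$-module. We write $\mu_\ell\in\Z_\ell$ for the components of
an element $\mu\in\Zhat$.

\begin{definition}
\label{def degree}
Let $\Gamma$ and $\Delta$ be finitely generated groups, let
$z\in H_n(\Gamma;\Z)$ and $w\in H_n(\Delta;\Z)$, and let $\mu\in\Zhat$.
An isomorphism $\Phi:\widehat\Gamma\to\widehat\Delta$ \emph{has degree
$\mu$ with respect to $z$ and $w$} if
\[
(f|_\Delta)_*(w)=\mu\cdot(f\Phi|_\Gamma)_*(z)\quad\text{in }H_n(Q;\Z)
\]
for every continuous homomorphism $f$ from $\widehat\Delta$ to a finite
group $Q$.
\end{definition}

If $\mu$ is a unit, then $\Phi^{-1}$ has degree $\mu^{-1}$ with respect
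to $w$ and $z$.

\begin{lemma}
\label{lem degree}
Let $M$ and $N$ be closed oriented aspherical $n$-manifolds with
fundamental groups $\Gamma$ and $\Delta$. If $\Gamma$ is good, every
isomorphism $\Phi:\widehat\Gamma\to\widehat\Delta$ has a degree
$\mu\in\Zhat$ with respect to $[M]$ and $[N]$. If $\Delta$ is good as
well, we may take $\mu\in\Zhat^\times$.
\end{lemma}

\begin{proof}
For every $m\geq1$, pulling back by $\Phi$ and evaluating on $[M]$ is an
isomorphism $H^n(\widehat\Delta;\Z/m)\cong\Z/m$. Under this
identification, evaluation on $[N]$ is multiplication by an element of
$\Z/m$, which is invertible if $\Delta$ is good. These elements are
compatible as $m$ varies and define $\mu$. The equality of
Definition~\ref{def degree} holds after evaluating any class of
$H^n(Q;\Z/m)$. This suffices, since every homomorphism
$H_n(Q;\Z)\to\Z/m$ is given by such a class.
\end{proof}

\section{The $K$-theory class of a representation}
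\label{sec classes}

From now on, and until further notice, $n=2r-1$ is odd with $r\geq2$.

\subsection{The rational class and the Borel regulator}
\label{subsec rational}

Let $K$ be a field. The block sum of matrices turns $BGL(K)^+$ into a
connected $H$-space. By the Milnor-Moore theorem, the Hurewicz
homomorphism gives a decomposition
\[
H_n(GL(K);\Q)=\bigl(K_n(K)\otimes\Q\bigr)\oplus D_n,
\]
where $D_n$ is spanned by the products of two classes of positive
degree.

\begin{definition}
For $z\in H_n(\Gamma;\Z)$ and $\rho:\Gamma\to GL_d(K)$, the class
$\beta(z,\rho)\in K_n(K)\otimes\Q$ is the first component of
$\rho_*(z)$.
\end{definition}

This class is natural in $K$. The Borel class $b_r\in H^n(GL(\C);\R)$ is
additive for block sums and hence vanishes on $D_n$. The Borel
regulator $\reg:K_n(\C)\otimes\Q\to\R$ therefore satisfies
$\reg\beta(z,\rho)=\langle\rho^*b_r,z\rangle$, see \cite{Bur}.

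The next result is essentially contained in \cite{Gon} and \cite{Kue}.
We give a proof in Appendix~\ref{sec volume}.

\begin{proposition}
\label{prop volume}
There are an integer $d_n$ and a real number $a_n\neq0$, depending only
on $n$, such that every closed oriented hyperbolic $n$-manifold $N$
admits a representation $\rho_N:\pi_1(N)\to GL_{d_n}(\Qbar)$ with
\[
\reg\beta([N],\rho_N)=a_n\vol(N).
\]
\end{proposition}

\subsection{\'Etale Chern classes}
\label{subsec etale}

Let $\ell$ be a prime and $A$ a commutative ring in which $\ell$ is
invertible. We set
\[
H^1(A,\Z_\ell(r))=\varprojlim_m H^1_{\text{\'et}}(\Spec A,\Z/\ell^m(r)).
\]
If $A$ is a number field, a ring of $S$-integers or a finite field, this
is the continuous cohomology of the \'etale fundamental group of
$\Spec A$.

A representation $\rho:\Gamma\to GL_d(A)$ has Chern classes $c_j(\rho)$
in the $\Gamma$-equivariant \'etale cohomology of $\Spec A$, of degree
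$2j$ and with coefficients in $\Z/\ell^m(j)$, see \cite{Gro} and
\cite[Section~II]{Sou}. The action on $\Spec A$ is trivial, so there are
slant products
\[
c_j(\rho)/x\in H^{2j-i}_{\text{\'et}}(\Spec A,\Z/\ell^m(j))
\qquad\text{for } x\in H_i(\Gamma;\Z).
\]
They are compatible as $m$ varies.

\begin{definition}
For $z\in H_n(\Gamma;\Z)$ we denote by
$e_\ell(z,\rho)\in H^1(A,\Z_\ell(r))$ the class $c_r(\rho)/z$.
\end{definition}

This class is additive in $z$ and natural in both $\Gamma$ and $A$. It
depends only on $\rho_*(z)\in H_n(GL(A);\Z)$. Composing with the
Hurewicz homomorphism, one obtains Soul\'e's Chern class
\[
c_{r,1}:K_n(A)\longrightarrow H^1(A,\Z_\ell(r)).
\]
We need the following facts about this map.

\begin{theorem}
\label{thm Soule}
Let $K$ be a number field and $\ell$ any prime.
\begin{enumerate}
\item The group $K_n(K)=K_n(\OO_K)$ is finitely generated, and the map
$K_n(K)\otimes\Z_\ell\to H^1(K,\Z_\ell(r))$ induced by $c_{r,1}$ has
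finite kernel.
\item If $n=3$ and $\sqrt{-1}\in K$, this map is injective. \qed
\end{enumerate}
\end{theorem}

Part (1) is due to Quillen, Borel and Soul\'e \cite{Sou,Sou2}; for an
account which includes $\ell=2$ see \cite[Section~2.1]{BJGRY}. Part (2)
is the theorem of Levine \cite{Lev} and Merkurjev-Suslin \cite{MS} that
$c_{2,1}$ identifies the $\ell$-adic completion of $K_3^{\rm ind}(K)$
with $H^1(K,\Z_\ell(2))$, together with the vanishing of the Milnor
group $K_3^M(K)$ of a totally imaginary number field \cite{BT}.

\begin{lemma}
\label{lem compare}
Let $K$ be a number field and $\rho:\Gamma\to GL_d(K)$. Then
$e_\ell(z,\rho)=c_{r,1}(\beta(z,\rho))$ in
$H^1(K,\Z_\ell(r))\otimes\Q$.
\end{lemma}

\begin{proof}
It is enough to show that $e_\ell$ vanishes on the product of
$x\in H_i(GL(K);\Z)$ and $y\in H_j(GL(K);\Z)$, where $i,j>0$ and
$i+j=n$. By the Whitney formula its value is a signed sum of the classes
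$(c_a/x)\cup(c_b/y)$ with $a+b=r$. The degrees of the two factors add up
to $1$, so one of them, say $2a-i$, is at most $0$. If it is negative,
then $c_a/x=0$. If it is zero, then $a>0$, and $c_a/x$ comes from
$\varprojlim_m H^0(K,\Z/\ell^m(a))=0$.
\end{proof}

\section{Reduction modulo primes}
\label{sec reduction}

A representation over a finite field extends to the profinite
completion, so it can be moved across a profinite isomorphism. In this
section we show that this is enough to move $K$-theory classes. We write
$k_\p$ for the residue field of a prime $\p$, and an overline for
reduction modulo $\p$.

\subsection{Finitely many classes over all finite fields}

\begin{lemma}
\label{lem constant}
Let $Y=\Spec A$ be a smooth, geometrically connected affine variety over
a finite field $k$, and let $\ell\neq\operatorname{char}k$. Every class
in $H^1(A,\Z_\ell(r))$ takes the same value at all points of $Y(k)$.
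\end{lemma}

\begin{proof}
The Hochschild-Serre spectral sequence gives, after passing to the
limit, an exact sequence
\[
0\to H^1(k,\Z_\ell(r))\to H^1(A,\Z_\ell(r))\to
H^1(Y_{\bar k},\Z_\ell(r))^{\Gal(\bar k/k)}.
\]
The module $H^1(Y_{\bar k},\Z_\ell)$ is torsion free. The eigenvalues of
the geometric Frobenius on it have complex absolute value $|k|^{1/2}$ or
$|k|$, see \cite{Del}. As $r\geq2$, none of them equals $|k|^r$, and the
last term vanishes. So every class is pulled back from $\Spec k$.
\end{proof}

\begin{proposition}
\label{prop list}
Let $\Gamma$ be a finitely generated group and $\G\subset GL_d$ a closed
subgroup scheme over $\Z$. There exist a number field $K_0$, a finite
set of primes $S_0$, and representations
\[
\rho_1,\dots,\rho_t:\Gamma\longrightarrow\G(\OO_{K_0,S_0})
\]
with the following property. For every homomorphism from
$\OO_{K_0,S_0}$ to a finite field $k$ and every
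$\sigma:\Gamma\to\G(k)$, there is an index $i$ such that
\[
e_\ell(z,\sigma)=e_\ell(z,\bar\rho_i)\quad\text{in }H^1(k,\Z_\ell(r))
\]
for all $z\in H_n(\Gamma;\Z)$ and all $\ell\neq\operatorname{char}k$.
\end{proposition}

\begin{proof}
The representation scheme $X=\Hom(\Gamma,\G)$ is affine and of finite
type over $\Z$. Partition $X_{\Qbar}$ into finitely many smooth,
connected, affine, locally closed subvarieties $X_1,\dots,X_t$, and
choose points $\rho_i\in X_i(\Qbar)$. All these data are defined over a
number field $K_0$.

By the usual spreading out \cite[\S\S8, 9, 17]{EGA}, for $S_0$ large
enough the $X_i$ extend to locally closed affine subschemes of $X$ over
$\OO_{K_0,S_0}$, which are smooth with geometrically connected fibres,
and the $\rho_i$ extend to sections. The complement of their union is
constructible and has empty generic fibre. After enlarging $S_0$ again,
it is empty.

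Now $\sigma$ is a $k$-point of $X$, hence of some $X_i$. Let $A$ be the
coordinate ring of $X_i\otimes k$ and $u:\Gamma\to GL_d(A)$ the
universal representation. The class $e_\ell(z,u)$ takes the value
$e_\ell(z,\sigma)$ at $\sigma$ and the value $e_\ell(z,\bar\rho_i)$ at
$\bar\rho_i$. These are equal by Lemma~\ref{lem constant}.
\end{proof}

\subsection{Detecting classes at one prime}

It is important in the next lemma that the classes may belong to
different primes $\ell$.

\begin{lemma}
\label{lem detect}
Let $K$ be a number field, $S$ a finite set of primes of $K$, and
$\ell_1,\dots,\ell_t$ prime numbers, not necessarily distinct. Let
\[
x_i\in H^1(\OO_{K,S}[1/\ell_i],\Z_{\ell_i}(r)),\qquad 1\leq i\leq t,
\]
be non-zero classes. Then there is a prime $\p\notin S$, not dividing
any $\ell_i$, such that the image of $x_i$ in
$H^1(k_\p,\Z_{\ell_i}(r))$ is non-zero for every $i$.
\end{lemma}

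\begin{proof}
Suppose first that $x_i$ is a torsion class. It is then the boundary of
a non-zero Galois invariant element of $\Q_{\ell_i}/\Z_{\ell_i}(r)$.
Since $H^0(k_\p,\Q_{\ell_i}(r))=0$, the boundary map is injective over
$k_\p$. So $x_i$ has non-zero image at every prime under consideration,
and we may assume that no $x_i$ is torsion.

Let $K_\infty$ be obtained from $K$ by adjoining all roots of unity, and
put $H=\Gal(\Qbar/K_\infty)$. A continuous cocycle $\xi_i$ representing
$x_i$ restricts to a homomorphism $H\to\Z_{\ell_i}(r)$. If this
homomorphism were zero, $x_i$ would be inflated from
$H^1(\Gal(K_\infty/K),\Z_{\ell_i}(r))$. As $\Gal(K_\infty/K)$ is
abelian, that module is killed by $\chi(g)^r-1$ for every $g$, where
$\chi$ is the $\ell_i$-adic cyclotomic character. It is therefore a
torsion module, which contradicts our assumption.

Hence the kernel of $\xi_i|_H$ is a closed subgroup of infinite index in
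$H$, and has Haar measure zero. We can thus find $h\in H$ with
$\xi_i(h)\neq0$ for all $i$, and then $m$ such that
$\xi_i(h)\not\equiv0\pmod{\ell_i^m}$ for all $i$.

Choose a finite Galois extension $K'/K$ which contains the $\ell_i^m$-th
roots of unity and through whose Galois group each $\xi_i$ factors
modulo $\ell_i^m$. By Chebotarev's theorem, there are infinitely many
primes $\p$ of $K$ for which the image of $h$ in $\Gal(K'/K)$ is a
Frobenius element. For such a $\p$ the Galois group of $k_\p$ acts
trivially on $\Z/\ell_i^m(r)$. The image of $x_i$ in
$H^1(k_\p,\Z/\ell_i^m(r))$ is then the homomorphism which sends
Frobenius to $\xi_i(h)$, and this is non-zero.
\end{proof}

\subsection{Moving classes across a profinite isomorphism}

The representations $\rho_1,\dots,\rho_t$ in the following theorem
depend only on $\Gamma$ and $\G$.

\begin{theorem}
\label{transport}
Let $\Gamma$, $\G$, $K_0$ and $\rho_1,\dots,\rho_t$ be as in
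Proposition~\ref{prop list}. Let $\Delta$ be a finitely generated group
and $\Phi:\widehat\Gamma\to\widehat\Delta$ an isomorphism of degree
$\mu\in\Zhat$ with respect to $z\in H_n(\Gamma;\Z)$ and
$w\in H_n(\Delta;\Z)$. Then, for every number field $K\supset K_0$ and
every $\rho:\Delta\to\G(K)$, there is a single index $i$ such that
\[
e_\ell(w,\rho)=\mu_\ell\, e_\ell(z,\rho_i)
\quad\text{in }H^1(K,\Z_\ell(r))
\]
for all primes $\ell$.
\end{theorem}

\begin{proof}
Choose a finite set $S$ of primes of $K$, containing those above $S_0$,
such that $\rho$ takes values in $\G(\OO_{K,S})$. All the classes in the
statement are then defined over $\OO_{K,S}[1/\ell]$. If the theorem
fails, we can find for each $i$ a prime $\ell_i$ such that
\[
x_i=e_{\ell_i}(w,\rho)-\mu_{\ell_i}\,e_{\ell_i}(z,\rho_i)
\in H^1(\OO_{K,S}[1/\ell_i],\Z_{\ell_i}(r))
\]
is non-zero. Let $\p$ be a prime given by Lemma~\ref{lem detect}, and
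put $k=k_\p$.

The reduction $\bar\rho$ takes values in the finite group $\G(k)$, so it
extends to a continuous homomorphism $f:\widehat\Delta\to\G(k)$. Set
$\sigma=f\Phi|_\Gamma$. By the definition of the degree,
\[
\bar\rho_*(w)=\mu\cdot\sigma_*(z)\quad\text{in }H_n(\G(k);\Z).
\]
For $\ell\neq\operatorname{char}k$ we apply to this equality the map
$e_\ell$ of the inclusion $\G(k)\subset GL_d(k)$. It is a homomorphism
from a finite group to a $\Z_\ell$-module, so it transforms
multiplication by $\mu$ into multiplication by $\mu_\ell$. Thus
$e_\ell(w,\bar\rho)=\mu_\ell\,e_\ell(z,\sigma)$.

By Proposition~\ref{prop list} there is an index $i$ with
$e_\ell(z,\sigma)=e_\ell(z,\bar\rho_i)$ for all
$\ell\neq\operatorname{char}k$. Taking $\ell=\ell_i$, we find that $x_i$
has zero image in $H^1(k,\Z_{\ell_i}(r))$. This contradicts the choice
of $\p$.
\end{proof}

\begin{corollary}
\label{cor integer}
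In the situation of Theorem~\ref{transport}, and for the same index $i$,
we have
\[
\beta(w,\rho)=\mu_\ell\,\beta(z,\rho_i)
\quad\text{in }K_n(K)\otimes\Q_\ell
\]
for all $\ell$. If $\beta(w,\rho)\neq0$, then $\mu$ is a non-zero
rational integer and $\beta(w,\rho)=\mu\,\beta(z,\rho_i)$.
\end{corollary}

\begin{proof}
The first assertion follows from Lemma~\ref{lem compare} and
Theorem~\ref{thm Soule}(1). If $\beta(w,\rho)\neq0$, then
$\beta(z,\rho_i)\neq0$ too. Choose a $\Q$-linear form $\lambda$ on
$K_n(K)\otimes\Q$ with $\lambda(\beta(z,\rho_i))=1$, and let
$a=\lambda(\beta(w,\rho))\in\Q$. Then $\mu_\ell=a$ for every $\ell$. So
$a$ is integral at every prime, $\mu=a\in\Z$, and the remaining
assertions follow.
\end{proof}

\section{Recovering the volume, the general case}
\label{sec general}

\subsection{The set of all $K$-theory classes}

\begin{proof}[Proof of Theorem~B]
Applying Corollary~\ref{cor integer} to the identity of the completion
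of $\pi_1(M)$, with $z=w=[M]$ and $\mu=1$, shows that $B_\G(M)$ consists
of the finitely many classes $\beta([M],\rho_i)$. The same holds for
$N$.

If all the sets $B_\G(M)$ and $B_\G(N)$ are reduced to zero, there is
nothing more to prove. Otherwise we may assume by symmetry that $N$
carries a non-zero class. Fix an isomorphism $\Phi$ between the two
completions. By Lemma~\ref{lem degree} it has a degree
$\mu\in\Zhat^\times$, and by Corollary~\ref{cor integer} this degree is
an integer. So $\mu=\pm1$, and we orient $M$ so that $\mu=1$. The
corollary now gives $B_\G(N)\subset B_\G(M)$ for every $\G$. Applied to
$\Phi^{-1}$, it gives the opposite inclusion.
\end{proof}

\subsection{Hyperbolic manifolds}

\begin{theorem}
\label{thm volumes}
Let $M$ be a closed oriented aspherical manifold of odd dimension
$n\geq3$ with good fundamental group. There is a finite set $V(M)$ of
positive real numbers with the following property. If $N$ is a closed
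orientable hyperbolic $n$-manifold and $\pi_1(N)$ has the same finite
quotients as $\pi_1(M)$, then $\vol(N)$ is an integer multiple of an
element of $V(M)$. If moreover $\pi_1(N)$ is good, then
$\vol(N)\in V(M)$.
\end{theorem}

\begin{proof}
Take $\G=GL_{d_n}$, with $d_n$ and $a_n$ as in
Proposition~\ref{prop volume}, and let $\rho_1,\dots,\rho_t$ be the
representations of $\pi_1(M)$ given by Proposition~\ref{prop list}. We
define $V(M)$ to be the set of the non-zero numbers among
\[
|a_n^{-1}\reg\beta([M],\rho_i)|,\qquad 1\leq i\leq t.
\]
Orient $N$, and let $\mu$ be a degree of an isomorphism between the two
completions, as in Lemma~\ref{lem degree}. The class
$\beta([N],\rho_N)$ is non-zero, since its regulator is $a_n\vol(N)$. By
Corollary~\ref{cor integer}, $\mu$ is a non-zero integer and
\[
a_n\vol(N)=\mu\cdot\reg\beta([M],\rho_i)
\]
for some $i$. If $\pi_1(N)$ is good, then $\mu$ is a unit of $\Zhat$, so
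$\mu=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Here $n\geq3$ may have either parity. Let $N$ be a closed hyperbolic
manifold whose fundamental group is good and has the same completion as
$\pi_1(M)$. Then $H^*(M;\F_2)\cong H^*(N;\F_2)$, so $M$ and $N$ have the
same dimension and the same Euler characteristic. If $n$ is even, they
have the same volume by the Gauss-Bonnet theorem.

Let $n$ be odd. Put $N'=N$ if $N$ is orientable, and let $N'$ be its
orientation cover otherwise. The isomorphism of completions matches $N'$
with a cover $M'$ of $M$ of degree at most $2$. The groups $\pi_1(M')$
and $\pi_1(N')$ are good and have isomorphic completions. In particular
$H^n(M';\F_3)\cong H^n(N';\F_3)\neq0$, so $M'$ is orientable. By
Theorem~\ref{thm volumes} we have $\vol(N')\in V(M')$. As there are only
finitely many choices for $M'$, the volume of $N$ lies in a finite set
which depends only on $M$.

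It remains to recall that only finitely many closed hyperbolic
$n$-manifolds have a given volume. This is a theorem of Wang \cite{Wang}
for $n\geq4$, and of J{\o}rgensen and Thurston \cite{Thu} for $n=3$.
\end{proof}

The proof of Theorem~\ref{thm volumes} also gives the following.

\begin{corollary}
Let $M$ be a closed oriented hyperbolic manifold of odd dimension
$n\geq3$ with good fundamental group $\Gamma$. Every automorphism of
$\widehat\Gamma$ acts on $\varprojlim_m H^n(\widehat\Gamma;\Z/m)\cong\Zhat$
by $\pm1$. \qed
\end{corollary}

This is not a formal property of good groups. For a torus every element
of $\Zhat^\times$ occurs.

\begin{remark}
\label{rem limit}
The proof produces a representation of $\pi_1(M)$ whose regulator is
$\pm a_n\vol(N)$. To conclude that $\vol(M)=\vol(N)$ one would like to
know that the regulator of this representation cannot exceed that of
$\rho_M$ in absolute value. We do not know this for $n\geq5$. The
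difficulty is that the finite quotients give no evident control on the
real form of the group in which the representation takes its values.
\end{remark}

\section{Recovering the Bloch invariant, the case of $3$-manifolds}
\label{sec three}

We now take $n=3$ and $\G=SL_2$. Let $N$ be a closed oriented hyperbolic
$3$-manifold. A Spin-structure on $N$ amounts to a lift
$\rho:\pi_1(N)\to SL_2(\C)$ of the holonomy. By its construction in
\cite{MPS}, the class $\gamma(N)$ is sent to $\rho_*[N]$ by the Hurewicz
homomorphism $K_3(\C)\to H_3(SL(\C);\Z)$. The kernel of this
homomorphism is $\{-1\}\cdot K_2(\C)$, see \cite{Sus}, and it vanishes
because $K_2(\C)$ is divisible. So $\gamma(N)$ is determined by
$\rho_*[N]$.

The Borel class $b_2$ restricts on $SL_2(\C)$ to a non-zero multiple of
the volume class. Consequently the volume $\vol(\sigma)$ of any
representation $\sigma:\pi_1(M)\to SL_2(\C)$ depends only on
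$\sigma_*[M]\in H_3(SL(\C);\Z)$. We will use the volume rigidity theorem
of Gromov, Thurston and Goldman \cite[Theorem~6.1]{Dun}: if $M$ is
closed and hyperbolic, then $|\vol(\sigma)|\leq\vol(M)$, and equality
implies that the induced representation in $PSL_2(\C)$ is discrete and
faithful.

\begin{proof}[Proof of Theorem~C]
Both fundamental groups are good, by Example~\ref{ex good}. Let $\rho$
be the lift of the holonomy of $N$ given by the Spin-structure. By local
rigidity we may assume that $\rho$ takes values in $SL_2(K)$, for a
number field $K$ containing $K_0$ and $\sqrt{-1}$. As
$\beta([N],\rho)\neq0$, Lemma~\ref{lem degree} and
Corollary~\ref{cor integer} show that an isomorphism between the
completions has degree $\pm1$. We orient $M$ so that the degree is $1$.
Theorem~\ref{transport} then provides
$\rho_i:\pi_1(M)\to SL_2(K)$ with
\[
e_\ell([N],\rho)=e_\ell([M],\rho_i)\quad\text{for all }\ell.
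\]

The space $BSL(K)^+$ is simply connected, so the Hurewicz homomorphism
$K_3(K)\to H_3(SL(K);\Z)$ is onto. Let $x\in K_3(K)$ map to
$\rho_*[N]-(\rho_i)_*[M]$. Then $c_{2,1}(x)=0$ for all $\ell$, and $x=0$
by Theorem~\ref{thm Soule}. We conclude that
\[
\rho_*[N]=(\rho_i)_*[M]\quad\text{in }H_3(SL(\C);\Z).
\]

In particular $\vol(N)=\vol(\rho_i)\leq\vol(M)$. Exchanging the roles of
$M$ and $N$ gives the opposite inequality, so $\vol(\rho_i)=\vol(M)$. By
volume rigidity and Mostow rigidity, $\rho_i$ lifts the holonomy of $M$
for one of its two orientations. Since $\vol(\rho_i)$ is positive, this
is the orientation we have chosen. Thus $\rho_i$ defines a
Spin-structure on $M$, and for this structure $\gamma(M)=\gamma(N)$. The
Bloch invariant, the volume and the Chern-Simons invariant are all
functions of this class.
\end{proof}

\appendix
\section{The Borel class and the volume form}
\label{sec volume}

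We prove Proposition~\ref{prop volume}. The $r$-th exterior power of the
standard representation of $SO_{2r}(\C)$ splits as $W\oplus W'$,
according to the two eigenvalues of the Hodge star. Let $d=d_n$ be the
dimension of $W$. We restrict $W$ to the real form $SO^0(n,1)$, the
group of orientation preserving isometries of hyperbolic $n$-space. By
Weil's local rigidity \cite{Weil}, the holonomy of $N$ can be conjugated
so as to have algebraic entries. Since $W$ is defined over $\Qbar$, its
composite with the holonomy is a representation
$\rho_N:\pi_1(N)\to GL_d(\Qbar)$.

Write $\mathfrak{so}(n,1)=\mathfrak{so}(n)\oplus\mathfrak m$ for the
Cartan decomposition, so that $\mathfrak{so}(n)\oplus i\mathfrak m$ is
the Lie algebra of the compact form $SO(2r)$. Give $W$ a Hermitian metric
invariant under $SO(2r)$. Then $\mathfrak m$ acts by Hermitian matrices,
and $W$ induces an equivariant map from hyperbolic space to
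$GL_d(\C)/U(d)$. Consider the alternating form
\[
\omega(X_1,\dots,X_n)=\sum_{\tau\in\mathfrak S_n}
\operatorname{sgn}(\tau)\operatorname{tr}(X_{\tau(1)}\cdots X_{\tau(n)})
\]
on complex matrices. Up to non-zero constants, its restriction to the
Hermitian matrices is the invariant form on $GL_d(\C)/U(d)$ which
represents $b_r$, and its restriction to $\mathfrak u(d)$ represents the
primitive class $x_r\in H^n(U(d);\Q)$ obtained by suspending $\ch_r$,
see \cite{Bur}.

The pull-back of the first form to hyperbolic space is invariant and of
top degree. So it is $a_n$ times the volume form for some constant
$a_n$, and $\reg\beta([N],\rho_N)=a_n\vol(N)$. It remains to see that
$a_n\neq0$, that is, that $\omega$ does not vanish on $W(\mathfrak m)$.

Let $\theta$ be the involution of $SO(2r)$ given by conjugation by the
reflection which commutes with $SO(n)$. Define
\[
F:S^n=SO(2r)/SO(n)\longrightarrow U(d),\qquad
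F(g)=W(g)\,W(\theta g)^{-1}.
\]
This map is equivariant, and its differential at the base point is $2W$
on $i\mathfrak m$. If $\omega$ vanished on $W(\mathfrak m)$, we would
have $F^*x_r=0$.

Now $W\circ\theta\cong W'$ and $x_r$ is primitive. Hence the pull-back
of $F^*x_r$ to $SO(2r)$ is the suspension of $\ch_r(W)-\ch_r(W')$. In
terms of the usual roots $y_1,\dots,y_r$ we have
\[
\ch(W)-\ch(W')=\pm\prod_{j=1}^r(e^{y_j}-e^{-y_j}),
\]
whose component of degree $2r$ is $\pm2^r$ times the Euler class. The
Euler class is indecomposable in $H^*(BSO(2r);\Q)$, so its suspension is
non-zero. Therefore $F^*x_r\neq0$ and $a_n\neq0$. \qed

\end{document}
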